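\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Approximation of noncommutative $L^p$-spaces]{Approximation of noncommutative $L^p$-spaces of groups: triangle complexes and linear groups of degree three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Poisson semigroup of a group acting on a CAT(0) complex of equilateral triangles is completely contractive on the noncommutative $L^4$-space of the group, for all complex times of argument at most $\pi/3$. For metrically proper actions it follows that the noncommutative $L^p$-spaces have the completely contractive approximation property when $4/3\le p\le 4$. This determines the exact range of exponents for all cocompact lattices on $\tilde A_2$-buildings, including the exotic ones. We obtain the same approximation property for every subgroup of $GL_3(K)$, where $K$ is an arbitrary field.
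\end{abstract}
\maketitle

\section{Introduction}

The von Neumann algebra $VN(\Gamma)$ of a discrete group $\Gamma$ carries a canonical trace, and hence a scale of noncommutative $L^p$-spaces $L^p(VN(\Gamma))$. Their elements have Fourier series $\sum_g a_g\lambda(g)$, and a basic question is whether these series admit a summation method. More precisely, one asks for finitely supported functions on $\Gamma$ which tend to $1$ pointwise and act on $L^p(VN(\Gamma))$ as completely contractive multipliers. If they exist, then $L^p(VN(\Gamma))$ has the completely contractive approximation property (CCAP). It then also has the completely bounded approximation property (CBAP) and the operator space approximation property (OAP), which are successively weaker.

For $\Gamma=\Z$ one can truncate the Abel means $e^{-t|n|}$. For a free group Haagerup \cite{Haa} replaced $|n|$ by the word length. The point is that the distance $d$ of a tree is conditionally negative definite, so that the Poisson semigroup
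$$\lambda(g)\mapsto e^{-t\,d(o,go)}\lambda(g)$$
is completely positive. Junge and Ruan \cite{JR} obtained the OAP for all $1<p<\infty$ whenever $\Gamma$ has the approximation property of Haagerup and Kraus.

In higher rank the answer depends on $p$. Lafforgue and de la Salle \cite{LdlS} proved that the OAP fails for $p\notin[4/3,4]$ when $\Gamma$ is a lattice in $SL_3(F)$, with $F=\R$ or $F$ a non-archimedean local field. L\'ecureux, de la Salle and Witzel \cite{LSW} extended this obstruction to lattices on arbitrary locally finite $\tilde A_2$-buildings. For the remaining exponents (see the question in \cite{dLdlS}), Lai and Liu \cite{LL} have recently established the CCAP for lattices in $SL_3(F)$ over every local field $F$. This leaves open the lattices on exotic buildings. These have no ambient algebraic group, and in the cocompact case all their finite dimensional linear representations have finite image \cite{BCL}.

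We settle the exotic case as part of a result on a much larger class of spaces. Suppose that $\Gamma$ acts simplicially on a CAT(0) complex of equilateral triangles, with graph distance $d$ and base vertex $o$. The complex need not be a building or locally finite. We prove that
$$\big\|\lambda(g)\mapsto e^{-\zeta\, d(o,go)}\lambda(g)\big\|_{cb(L^4(VN(\Gamma)))}\le 1,\qquad |\arg\zeta|\le \pi/3,$$
and that $L^p(VN(\Gamma))$ has the CCAP for $4/3\le p\le4$ if the action is metrically proper (Theorem \ref{thm-complex}). Neither the angle nor the interval of exponents can be enlarged. In particular, for every cocompact $\tilde A_2$-lattice and $1<p<\infty$,
$$\text{OAP}\iff\text{CBAP}\iff\text{CCAP}\iff 4/3\le p\le 4.$$
We also prove the CCAP in this range for \emph{every} subgroup of $GL_3(K)$, for \emph{every} field $K$ (Theorem \ref{thm-linear}). The case of lattices in $SL_3(F)$ is due to Lai and Liu, although we do not use their result.

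Since $\tilde A_2$-lattices have property (T), the distance is not conditionally negative definite in general. Our substitute is a symmetric function $T$ of three points such that $T(x,y,z)-d(y,z)$ is a positive definite kernel in $(y,z)$ for each $x$. In a tree, $T$ is the total length of the tripod spanned by $x,y,z$. In a triangle complex we construct $T$ by counting the vertices of an interval which have only one neighbour closer to $x$. Given such a function, the derivative of the fourth power of the $L^4$-norm along the semigroup is minus a sum of squares.

Section \ref{sec-prelim} contains the facts on multipliers and triangle complexes that we use. In section \ref{sec-tripod} we introduce tripod functions and prove the $L^4$-estimate. Section \ref{sec-complex} shows that triangle complexes give rise to tripod functions, and draws the consequences for $\tilde A_2$-lattices. Linear groups are treated in section \ref{sec-linear}, which ends with an application to embeddings of von Neumann algebras.

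\section{Preliminaries}\label{sec-prelim}

\subsection{Fourier multipliers and approximation}\label{subsec-mult}

A function $\varphi:\Gamma\to\C$ acts on finite sums with coefficients in $M_n$ by
$$M_\varphi\Big(\sum_g a_g\otimes\lambda(g)\Big)=\sum_g\varphi(g)\,a_g\otimes\lambda(g).$$
For $1<p<\infty$ let $\|\varphi\|_{p,cb}$ be the supremum over $n$ of the norms of these maps on $L^p(M_n\otimes VN(\Gamma))$. This is the completely bounded norm of $M_\varphi$ on $L^p(VN(\Gamma))$; see \cite{Pis} and \cite[Section 1.1]{LdlS}. Recall that the CCAP means that the identity is a point-norm limit of completely contractive maps of finite rank.

We put
$$\M=\{\varphi:\|\varphi\|_{4,cb}<\infty\},\qquad \|\varphi\|_\M=\|\varphi\|_{4,cb}.$$
This norm dominates the supremum norm, and its unit ball is closed under pointwise limits. Thus $\M$ is a commutative Banach algebra under pointwise multiplication. We have
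\begin{equation}\label{eq-interpolation}
\|\varphi\|_{p,cb}\le\|\varphi\|_\M,\qquad 4/3\le p\le4.
\end{equation}
Indeed, the transpose of $M_\varphi$ for the trace duality has symbol $g\mapsto\varphi(g^{-1})$. The trace preserving anti-automorphism $a\otimes\lambda(g)\mapsto a^t\otimes\lambda(g^{-1})$ conjugates it back to $M_\varphi$. This gives the case $p=4/3$, and interpolation gives the others.

Let $\M_0$ be the norm closure of the finitely supported functions, a closed ideal of $\M$. The indicator of a point has norm one, so $\ell^1(\Gamma)\subseteq\M_0$. Let $\B$ be the \emph{pointwise} closure of the set of finitely supported functions of norm at most one. It contains the unit ball of $\M_0$. We call $\Gamma$ \emph{$L^4$-approximable} if $1\in\B$. By \eqref{eq-interpolation}, the space $L^p(VN(\Gamma))$ then has the CCAP for all $4/3\le p\le4$.

Extending a function on a subgroup by zero amounts to composing its multiplier with a conditional expectation, and does not increase its norm. Hence a group is $L^4$-approximable if all its finitely generated subgroups are.

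\subsection{Triangle complexes}\label{subsec-complex}

By a \emph{CAT(0) triangle complex} we mean a connected, simply connected simplicial complex $X$ of dimension at most two in which no vertex link has a cycle of length less than six. This is the condition for the metric in which all triangles are Euclidean and equilateral to be CAT(0) \cite[Chapter II.5]{BH}. Trees are examples. So are $\tilde A_2$-buildings, whose links are incidence graphs of projective planes.

We work only with vertices and with the graph distance $d$. Write $B_n(x)$ for the closed ball and
$$I(x,y)=\{v:d(x,v)+d(v,y)=d(x,y)\}$$
for the interval. A set of vertices is \emph{convex} if it contains the interval between any two of its points.

CAT(0) triangle complexes are the systolic complexes of dimension at most two. We use the following standard properties of systolic complexes, for which we refer to \cite{Che,JS} and to the summary in \cite[Section 2]{OP}.
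\begin{itemize}
\item Pairwise adjacent vertices span a simplex.
\item Balls are convex.
\item If all vertices of a simplex $\sigma$ are at distance $n\ge1$ from $x$, then the vertices at distance $n-1$ from $x$ which are adjacent to every vertex of $\sigma$ span a non-empty simplex.
\end{itemize}

An \emph{$x$-parent} of $v$ is a neighbour of $v$ which is closer to $x$. An edge is \emph{$x$-horizontal} if its endpoints are equidistant from $x$. Since $X$ has no four pairwise adjacent vertices, the last property has the following consequences.
\begin{enumerate}
\item[(P1)] A vertex $v\ne x$ has either one $x$-parent or two adjacent $x$-parents. In particular, intervals are finite.
\item[(P2)] The endpoints of an $x$-horizontal edge $uv$ have exactly one common $x$-parent, denoted by $\pi_x(uv)$.
\item[(P3)] No sphere contains a triangle.
\end{enumerate}

\section{Tripod functions on a discrete group}\label{sec-tripod}

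For a function $\ell$ on $\Gamma$ we write $\ell(x,y)=\ell(x^{-1}y)$.

\begin{defn}\label{def-tripod}
Let $\ell:\Gamma\to\R$ satisfy $\ell(e)=0$ and $\ell(g^{-1})=\ell(g)$. We call $\ell$ a \emph{tripod function} if there are vectors $\xi_x(y)$, $x,y\in\Gamma$, in a real Hilbert space $H$ such that $\xi_x(x)=0$ and
\begin{equation}\label{eq-T}
T(x,y,z):=\la\xi_x(y),\xi_x(z)\ra+\ell(y,z)
\end{equation}
is invariant under permutations and under simultaneous left translations of $x,y,z$.
\end{defn}

Comparing $T(x,y,y)$ with $T(y,x,y)$ gives
\begin{equation}\label{eq-norm}
\|\xi_x(y)\|^2=\ell(x,y),
\end{equation}
so a tripod function is non-negative.

\begin{ex}\label{ex-tripod}
(1) Conditionally negative definite functions are tripod functions. If $\ell(x,y)=\|b(x)-b(y)\|^2$, take $\xi_x(y)=b(y)-b(x)$. Then $2T(x,y,z)=\ell(x,y)+\ell(y,z)+\ell(z,x)$.

(2) A finite sum of tripod functions is a tripod function, as one sees by taking direct sums. So is the composition of a tripod function with a group homomorphism.
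\end{ex}

The definition is designed for the following identity on quadrilaterals. Complex inner products are linear in the first variable.

\begin{lem}\label{lem-quadrilateral}
Let $\ell$ be a tripod function and let $\zeta\in\C$ have real part $1$. In the complexification of $H\oplus H$ put
$$\theta_{x,x'}(y)=\Big(\xi_x(y)-\frac{\zeta}{2}\,\xi_x(x')\Big)\oplus\Big(\xi_{x'}(y)-\frac{\bar\zeta}{2}\,\xi_{x'}(x)\Big).$$
Define
\begin{align*}
Q(x,x';y,y')&=\la\theta_{x,x'}(y),\theta_{x,x'}(y')\ra,\\
P(x,x';y,y')&=\zeta\ell(x,y)+\bar\zeta\ell(x',y)+\zeta\ell(x',y')+\bar\zeta\ell(x,y').
\end{align*}
Then $Q$ is invariant under left translations and
\begin{multline}\label{eq-quadrilateral}
P(x,x';y,y')=Q(x,x';y,y')+Q(y,y';x,x')\\
+\Big(2-\frac{|\zeta|^2}{2}\Big)\big(\ell(x,x')+\ell(y,y')\big).
\end{multline}
\end{lem}

\begin{proof}
By \eqref{eq-T} and \eqref{eq-norm} the first components contribute
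\begin{multline*}
T(x,y,y')-\ell(y,y')-\frac{\bar\zeta}{2}\big(T(x,x',y)-\ell(x',y)\big)\\
-\frac{\zeta}{2}\big(T(x,x',y')-\ell(x',y')\big)+\frac{|\zeta|^2}{4}\ell(x,x')
\end{multline*}
to $Q(x,x';y,y')$. The contribution of the second components is obtained by exchanging $x$ with $x'$ and $\zeta$ with $\bar\zeta$. Since $\zeta+\bar\zeta=2$, we get
\begin{align*}
Q(x,x';y,y')={}&T(x,y,y')+T(x',y,y')-T(x,x',y)-T(x,x',y')\\
&+\frac12P(x,x';y,y')+\frac{|\zeta|^2}{2}\ell(x,x')-2\ell(y,y').
\end{align*}
This expression is left invariant. When the pairs $(x,x')$ and $(y,y')$ are exchanged, the first line changes sign and $P$ is unchanged. Adding the two expressions proves \eqref{eq-quadrilateral}.
\end{proof}

Deducing an $L^4$-bound from an algebraic identity goes back to M.\ Riesz and Cotlar, and was carried out on free groups by Mei and Ricard \cite{MR}. Here the identity is applied to the generator of a semigroup.

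\begin{thm}\label{thm-contraction}
If $\ell$ is a tripod function, then $\|e^{-\zeta\ell}\|_\M\le1$ whenever $|\arg\zeta|\le\pi/3$.
\end{thm}

\begin{proof}
It suffices to treat $e^{-t\zeta\ell}$, where $t\ge0$, $\operatorname{Re}\zeta=1$ and $|\zeta|\le2$. Let $a=\sum_g a_g\otimes\lambda(g)$ be a finite sum with $a_g\in M_n$. Put $a_{x,y}=a_{x^{-1}y}$ and
$$W_a(x,x';y,y')=\operatorname{Tr}\big(a_{x,y}\,a_{x',y}^*\,a_{x',y'}\,a_{x,y'}^*\big).$$
This function is left invariant and vanishes outside finitely many orbits in $\Gamma^4$. The Fourier coefficient of $aa^*$ at $x'$ is $\sum_y a_{e,y}a_{x',y}^*$, so
$$\|a\|_4^4=\|aa^*\|_2^2=\sum_{\Gamma\backslash\Gamma^4}W_a.$$
We can write $W_a$ as a Hilbert--Schmidt inner product in two ways:
$$W_a(x,x';y,y')=\la a_{x,y}a_{x',y}^*,\;a_{x,y'}a_{x',y'}^*\ra=\la a_{x,y'}^*a_{x,y},\;a_{x',y'}^*a_{x',y}\ra.$$
For fixed $x,x'$ the first expression gives
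\begin{align*}
\sum_{y,y'}Q(x,x';y,y')\,W_a(x,x';y,y')&=\Big\|\sum_y\theta_{x,x'}(y)\otimes a_{x,y}a_{x',y}^*\Big\|^2\ge0,\\
\sum_{y,y'}\ell(x,x')\,W_a(x,x';y,y')&=\ell(x,x')\Big\|\sum_y a_{x,y}a_{x',y}^*\Big\|^2\ge0.
\end{align*}
In the same way, the second expression shows that for fixed $y,y'$ the sums over $x,x'$ of $Q(y,y';x,x')W_a$ and of $\ell(y,y')W_a$ are non-negative. All four summands are left invariant. To sum over $\Gamma\backslash\Gamma^4$ we may therefore use representatives with $x=e$ for the first two, and representatives with $y=e$ for the last two. Since $|\zeta|\le2$, Lemma \ref{lem-quadrilateral} yields
$$\sum_{\Gamma\backslash\Gamma^4}P\,W_a\ge0.$$

Now let $a(t)=M_{e^{-t\zeta\ell}}\,a$. Then $W_{a(t)}=e^{-tP}W_a$, and the last inequality applied to $a(t)$ gives
$$\frac{d}{dt}\|a(t)\|_4^4=-\sum_{\Gamma\backslash\Gamma^4}P\,W_{a(t)}\le0.$$
Thus $\|a(t)\|_4\le\|a\|_4$ for $t\ge0$.
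\end{proof}

\begin{rem}\label{rem-angle}
The angle $\pi/3$ is the one found by Liskevich and Perelmuter \cite{LP} for symmetric Markov semigroups on $L^4$. It is already optimal for $\Z/2\Z=\{e,s\}$ acting on an edge. Indeed,
$$\|1+b\lambda(s)\|_4^4=1+4|b|^2+2\operatorname{Re}(b^2)+|b|^4.$$
If this does not increase along $t\mapsto e^{-t\zeta}b$ for any small $b$, then $|\zeta|\le2\operatorname{Re}\zeta$.
\end{rem}

We use complex times to truncate the semigroup. The analytic continuation in the next proof is a familiar device in the study of weak amenability; see for instance \cite{GH}.

\begin{prop}\label{prop-truncation}
Let $\ell$ be a tripod function.
\begin{enumerate}
\item If $\psi\in\M$ and $\psi e^{-s\ell}\in\M_0$ for some $s>0$, then $\psi e^{-t\ell}\in\M_0$ for every $t>0$.
\item If $\ell$ is integer valued and $t>0$, then $e^{-t\ell}$ is a norm limit of functions $\psi$ in the unit ball of $\M$ such that $\ell$ is bounded on the support of $\psi$.
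\end{enumerate}
\end{prop}

\begin{proof}
We first check that $\zeta\mapsto e^{-\zeta\ell}$ is holomorphic from the open sector $|\arg\zeta|<\pi/3$ into $\M$. Take a closed disc of radius $r$ in the sector, and compute the Taylor coefficients at its centre pointwise by Cauchy's formula. The unit ball of $\M$ is convex and pointwise closed, so by Theorem \ref{thm-contraction} the $k$-th coefficient has norm at most $r^{-k}$. The Taylor series therefore converges in $\M$ inside the disc.

Suppose that a closed ideal $\mathcal J$ of $\M$ contains $e^{-s\ell}$ for some $s>0$. The image of $e^{-\zeta\ell}$ in $\M/\mathcal J$ vanishes for real $\zeta\ge s$, hence on the whole sector. So $\mathcal J$ contains $e^{-t\ell}$ for every $t>0$.

(1) Apply this to $\mathcal J=\{\varphi\in\M:\psi\varphi\in\M_0\}$.

(2) Let $\mathcal J$ be the closure of the ideal of functions on whose support $\ell$ is bounded. The segment $2+i[-\pi,\pi]$ lies in the sector, and
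$$1_{\{\ell=k\}}=\frac{e^{2k}}{2\pi}\int_{-\pi}^{\pi}e^{iuk}\,e^{-(2+iu)\ell}\,du.$$
Hence $\|1_{\{\ell=k\}}\|_\M\le e^{2k}$, and $e^{-3\ell}=\sum_k e^{-3k}1_{\{\ell=k\}}$ belongs to $\mathcal J$. It follows that $e^{-t\ell}\in\mathcal J$. Since $\|e^{-t\ell}\|_\M\le1$, the approximating functions can be rescaled to lie in the unit ball.
\end{proof}

\section{Groups acting on triangle complexes}\label{sec-complex}

Throughout this section $X$ is a CAT(0) triangle complex.

\subsection{Intervals and convex sets}

We need two local conditions under which a vertex lies in an interval.

\begin{lem}\label{lem-interval}
Let $y,z$ be vertices of $X$.
\begin{enumerate}
\item If an edge $uv$ is both $y$-horizontal and $z$-horizontal, and $\pi_y(uv)\ne\pi_z(uv)$, then $u\in I(y,z)$.
\item If every $y$-parent $w$ of a vertex $u$ satisfies $d(w,z)>d(u,z)$, then $u\in I(y,z)$.
\end{enumerate}
\end{lem}

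\begin{proof}
In both parts put $m=d(y,u)$ and $n=d(z,u)$, and suppose that $d(y,z)<m+n$. Then $m\ge1$, and a geodesic from $y$ to $z$ contains a vertex $c$ with $d(y,c)\le m-1$ and $d(z,c)\le n$. The convex set $C=B_m(y)\cap B_n(z)$ contains the distinct vertices $u$ and $c$.

(1) Among the ordered edges $uv$ which satisfy the hypothesis and have the same values of $m$ and $n$, choose one with $d(u,c)$ minimal. Let $u'$ be a neighbour of $u$ closer to $c$. Then $u'\in C$, and $u'\ne v$ by minimality.

Since $u'\in B_m(y)$, either $u'$ is a $y$-parent of $u$ or the edge $uu'$ is $y$-horizontal. In these two cases consider respectively the sequences
$$v,\ \pi_y(uv),\ u'\qquad\text{and}\qquad v,\ \pi_y(uv),\ \pi_y(uu'),\ u',$$
and delete a repeated vertex if there is one. By (P1) the result is an embedded path $\gamma_y$ from $v$ to $u'$ in the link of $u$. Its length is at most three and its second vertex is $\pi_y(uv)$. Define $\gamma_z$ in the same way.

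The two paths have the same endpoints and different second vertices, so their union contains a cycle. This cycle has length at least six. Hence both paths have length three and they share no inner vertex. This means that $uu'$ is $y$-horizontal and $z$-horizontal, with $\pi_y(uu')\ne\pi_z(uu')$. The ordered edge $u'u$ now contradicts minimality.

(2) Let $u'\in C$ be a neighbour of $u$ closer to $c$. By hypothesis $u'$ is not a $y$-parent of $u$, so $uu'$ is $y$-horizontal. The vertex $w=\pi_y(uu')$ satisfies $d(w,z)=n+1$, which forces $d(u',z)=n$. Thus $uu'$ is $z$-horizontal and $\pi_z(uu')\ne w$. Part (1) gives $u\in I(y,z)$, a contradiction.
\end{proof}

\begin{lem}\label{lem-tree}
A non-empty convex set contained in a sphere spans a tree.
\end{lem}

\begin{proof}
Such a set spans a connected graph, which has no triangle by (P3). Suppose that it contains a cycle. Choose a vertex $o$ on the cycle, and a vertex $v$ on the cycle at maximal distance from $o$. If both neighbours of $v$ on the cycle are $o$-parents of $v$, they form a triangle with $v$ by (P1). Otherwise the cycle has an $o$-horizontal edge $uv$, and $\pi_o(uv)$ belongs to the set by convexity. This again gives a triangle.
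\end{proof}

\subsection{The distance as a tripod function}

For vertices $x,y$ we define the finite set
$$E_x(y)=\{v\in I(x,y): v\text{ has exactly one $x$-parent}\}.$$
Note that $E_x(x)=\emptyset$. In a tree, $E_x(y)$ is the geodesic from $x$ to $y$ with $x$ removed. In general its elements play the role of the join-irreducible elements of a distributive lattice. The following identity is our main geometric result.

\begin{thm}\label{thm-identity}
For all vertices $x,y,z$ of $X$ we have
$$|E_x(y)\cap E_x(z)|+d(y,z)=|E_y(x)\cap E_y(z)|+d(x,z).$$
\end{thm}

\begin{proof}
Let $N=d(x,y)$. We divide $I(x,y)$ into the layers
$$J_n=B_n(x)\cap B_{N-n}(y),\qquad 0\le n\le N,$$
and put
$$m_n=\min_{v\in J_n}d(v,z),\qquad Z_n=J_n\cap B_{m_n}(z),\qquad k_n=|Z_n|.$$
The set $Z_n$ is convex and lies in a sphere around $x$. By Lemma \ref{lem-tree} it spans a tree, which has $k_n-1$ edges. The $x$-parents of a vertex of $J_n$ lie in $J_{n-1}$, and the $y$-parents of a vertex of $J_{n-1}$ lie in $J_n$. In particular $|m_n-m_{n-1}|\le1$.

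We make two observations for $1\le n\le N$. Each has a counterpart with $x$ and $y$ exchanged.

\smallskip
(a) \emph{The set $J_n\cap I(x,z)$ equals $Z_n$ if $m_n<m_{n-1}$, and is empty otherwise.}

Indeed, every $v\in J_j$ satisfies $d(v,z)\ge d(x,z)-j$, with equality exactly when $v\in I(x,z)$. So if $v\in J_n\cap I(x,z)$, then $v\in Z_n$ and $m_n<m_{n-1}$. Conversely, if $m_n<m_{n-1}$ and $v\in Z_n$, then every $x$-parent of $v$ is farther from $z$ than $v$ is. Lemma \ref{lem-interval}(2) gives $v\in I(x,z)$.

\smallskip
(b) \emph{If $m_n\le m_{n-1}$ and $uv$ is an edge in $Z_{n-1}$, then the vertex $\pi_y(uv)\in J_n$ is at distance $m_{n-1}-1$ from $z$.}

Indeed, $uv$ is $y$-horizontal and $z$-horizontal. Passing through a vertex of $Z_n$ we see that
$$d(y,z)\le N-n+m_n<d(y,u)+d(u,z).$$
Lemma \ref{lem-interval}(1) therefore gives $\pi_y(uv)=\pi_z(uv)$.

\smallskip
Now let
$$a_n=|J_n\cap E_x(y)\cap E_x(z)|,\qquad b_n=|J_n\cap E_y(x)\cap E_y(z)|.$$
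We claim that
\begin{equation}\label{eq-layer}
a_n-b_{n-1}=(m_{n-1}-m_n)+(k_n-k_{n-1}),\qquad 1\le n\le N.
\end{equation}

Suppose first that $m_n=m_{n-1}$. Then $a_n=b_{n-1}=0$ by (a) and its counterpart. By (b) the tree $Z_{n-1}$ has no edge, so $k_{n-1}=1$. The counterpart of (b) gives $k_n=1$, and \eqref{eq-layer} holds.

Suppose next that $m_n=m_{n-1}-1$. By (a) and its counterpart, $b_{n-1}=0$ and $a_n$ is the number of vertices of $Z_n$ with exactly one $x$-parent. All $x$-parents of vertices of $Z_n$ lie in $Z_{n-1}$. A vertex $w\in Z_n$ with two $x$-parents thus determines an edge $uv$ in $Z_{n-1}$, and $w=\pi_y(uv)$ by (P2). By (b), every edge in $Z_{n-1}$ arises in this way. So exactly $k_{n-1}-1$ vertices of $Z_n$ have two $x$-parents, and $a_n=k_n-k_{n-1}+1$. This is \eqref{eq-layer}.

The case $m_n=m_{n-1}+1$ follows by exchanging $x$ and $y$.

Finally we sum \eqref{eq-layer} over $n$. Since $a_0=b_N=0$ and $k_0=k_N=1$, we obtain
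$$|E_x(y)\cap E_x(z)|-|E_y(x)\cap E_y(z)|=m_0-m_N=d(x,z)-d(y,z).\qedhere$$
\end{proof}

An action on $X$ is \emph{metrically proper} if $\{g:d(o,go)\le k\}$ is finite for every $k$. We can now state the principal result.

\begin{thm}\label{thm-complex}
Let $\Gamma$ act simplicially on a CAT(0) triangle complex $X$, let $o$ be a vertex, and put $\ell(g)=d(o,go)$.
\begin{enumerate}
\item The function $\ell$ is a tripod function. In particular, $M_{e^{-\zeta\ell}}$ is completely contractive on $L^p(VN(\Gamma))$ for $4/3\le p\le4$ and $|\arg\zeta|\le\pi/3$.
\item If the action is metrically proper, then $\Gamma$ is $L^4$-approximable. In particular, $L^p(VN(\Gamma))$ has the CCAP for $4/3\le p\le4$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) For $g,h\in\Gamma$ let $\xi_g(h)$ be the indicator of $E_{go}(ho)$, in the real $\ell^2$-space of the vertices. The function
$$(x,y,z)\mapsto|E_x(y)\cap E_x(z)|+d(y,z)$$
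is invariant under automorphisms of $X$ and is symmetric in $y,z$. It is symmetric in $x,y$ by Theorem \ref{thm-identity}. So Definition \ref{def-tripod} is satisfied, and we apply Theorem \ref{thm-contraction} and \eqref{eq-interpolation}.

(2) Sets on which $\ell$ is bounded are now finite. By Proposition \ref{prop-truncation}(2) we have $e^{-t\ell}\in\B$ for every $t>0$. Letting $t\to0$ gives $1\in\B$.
\end{proof}

\begin{rem}
By Example \ref{ex-tripod}(2), the theorem also holds for diagonal actions on finite products of CAT(0) triangle complexes, with the sum of the distances.
\end{rem}

\subsection{The case of $\tilde A_2$-lattices}

Let $\Gamma$ act properly and cocompactly on a locally finite thick building of type $\tilde A_2$. L\'ecureux, de la Salle and Witzel \cite{LSW} proved that $L^p(VN(\Gamma))$ fails the OAP for every $p\in(1,\infty)\setminus[4/3,4]$. Theorem \ref{thm-complex} covers all the other exponents.

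\begin{cor}\label{cor-building}
Let $\Gamma$ act properly and cocompactly on a locally finite thick building of type $\tilde A_2$, and let $1<p<\infty$. Each of the OAP, the CBAP and the CCAP holds for $L^p(VN(\Gamma))$ if and only if $4/3\le p\le4$.
\end{cor}

\section{Linear groups of degree three}\label{sec-linear}

Guentner, Higson and Weinberger \cite{GHW} proved the Haagerup property for countable subgroups of $GL_2(K)$ by combining discrete valuations with complex embeddings. We follow their scheme, with tripod functions in place of conditionally negative definite functions. Residue fields may be infinite here, so it matters that Theorem \ref{thm-complex} does not require local finiteness.

\subsection{The case of a discrete valuation}

Let $v:K^\times\to\Z$ be a discrete valuation with valuation ring $\mathcal O$ and uniformizer $\varpi$. The homothety classes of $\mathcal O$-lattices in $K^3$ are the vertices of an $\tilde A_2$-building on which $GL_3(K)$ acts \cite[Section 6.9]{AB}. Two distinct classes are adjacent if they have representatives with $\varpi L\subset L'\subset L$. Let $o$ be the class of $\mathcal O^3$. By Theorem \ref{thm-complex} and Example \ref{ex-tripod},
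$$\ell_v(g)=d(o,go)+|v(\det g)|$$
is an integer valued tripod function.

If $d(o,go)=k$, then $\varpi^{c+k}\mathcal O^3\subseteq g\mathcal O^3\subseteq\varpi^c\mathcal O^3$ for some integer $c$, and $v(\det g)\le3(c+k)$. The entries of $g$ therefore satisfy
\begin{equation}\label{eq-valuation}
v(g_{ij})\ge c\ge-\ell_v(g).
\end{equation}

\subsection{The case of the complex field}

\begin{prop}\label{prop-complex-field}
There are a tripod function $\ell_\C$ on $GL_3(\C)$ and a constant $c$ such that $\log\|g\|\le\ell_\C(g)+c$ for all $g$.
\end{prop}

\begin{proof}
We first work on $G=\{g:|\det g|=1\}$. Let $\sigma$ be the uniform probability measure on the unit sphere of $\C^3$, and let $\mu_g$ be its image under $u\mapsto gu/\|gu\|$. The measure $\mu_g$ has a bounded density with respect to $\sigma$. Put
\begin{align*}
h(g)&=\int\log\|gu\|\,d\sigma(u),\\
S(g,g')&=-\frac12\iint\log\big(1-|\la u,u'\ra|^2\big)\,d\mu_g(u)\,d\mu_{g'}(u').
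\end{align*}
Both integrals are finite. Expanding the logarithm gives $S(g,g')=\la\eta(g),\eta(g')\ra$, where
$$\eta(g)=\Big((2k)^{-1/2}\int(uu^*)^{\otimes k}\,d\mu_g(u)\Big)_{k\ge1}$$
belongs to a real Hilbert direct sum of spaces of Hermitian matrices. By unitary invariance, $S(e,g)$ is a constant $c_1$. Hence the vectors $\xi^1_x(y)=\eta(x^{-1}y)-\eta(e)$ satisfy
$$\la\xi^1_x(y),\xi^1_x(z)\ra=S(x^{-1}y,x^{-1}z)-c_1.$$

Next consider the symmetric, left invariant function
$$D(x,y,z)=\iiint\log|\det(xu,yu',zu'')|\,d\sigma(u)\,d\sigma(u')\,d\sigma(u'').$$
The linear functional $u\mapsto\det(u,a,b)$ has norm $(\|a\|^2\|b\|^2-|\la a,b\ra|^2)^{1/2}$. Integrating first in $u$, and writing $c_0=\int\log|u_1|\,d\sigma(u)$, we get
$$D(x,y,z)=c_0+h(x^{-1}y)+h(x^{-1}z)-S(x^{-1}y,x^{-1}z).$$
Consequently
\begin{equation}\label{eq-half}
\la\xi^1_x(y),\xi^1_x(z)\ra=h(x^{-1}y)+h(x^{-1}z)-D(x,y,z)+c_0-c_1.
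\end{equation}

Let $g^\vee=(g^t)^{-1}$. As $h$ depends only on singular values, $h(g^\vee)=h(g^{-1})$. Put
$$\ell(g)=h(g)+h(g^{-1}),\qquad \xi_x(y)=\xi^1_x(y)\oplus\xi^1_{x^\vee}(y^\vee).$$
By \eqref{eq-half} the function \eqref{eq-T} equals
$$\ell(x,y)+\ell(x,z)+\ell(y,z)-D(x,y,z)-D(x^\vee,y^\vee,z^\vee)+2(c_0-c_1),$$
which is symmetric and left invariant. So $\ell$ is a tripod function on $G$.

For a suitable unit vector $u_0$ we have $\|gu\|\ge\|g\|\,|\la u,u_0\ra|$, whence $h(g)\ge\log\|g\|+c_0$. Since $\|g^{-1}\|\ge1$ on $G$, it follows that $\ell(g)\ge\log\|g\|+2c_0$. By Example \ref{ex-tripod} the function
$$\ell_\C(g)=\ell\big(|\det g|^{-1/3}g\big)+\big|\log|\det g|\big|$$
has the required properties, with $c=-2c_0$.
\end{proof}

\subsection{The case of an arbitrary field}

We need a counting version of the discrete embeddability of finitely generated fields proved in \cite{GHW}.

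\begin{lem}\label{lem-ring}
Let $A$ be a finitely generated integral domain with fraction field $K$. There is a finite set $V$ of discrete valuations of $K$ with the following property. For every integer $k\ge0$ there are a finite set $\Sigma$ of embeddings $K\to\C$ and a constant $C$ such that, for all $R\ge1$,
$$\big|\{a\in A:\ v(a)\ge-k\ \text{for all }v\in V,\ \ |\iota(a)|\le R\ \text{for all }\iota\in\Sigma\}\big|\le CR^C.$$
The sets $V$ and $\Sigma$ are allowed to be empty.
\end{lem}

\begin{proof}
By Noether normalization, $K$ is a finite extension of a field $F=F_0(t_1,\dots,t_n)$, where $F_0$ is the prime field, and $A$ is integral over $A_0[t_1,\dots,t_n]$. Here $A_0=F_0$ in positive characteristic, and $A_0=\Z[1/N]$ for some $N\ge1$ in characteristic zero. Put $m=[K:F]$.

On $F$ take the valuation given by minus the total degree, if $n\ge1$. In characteristic zero take also the Gauss valuations at the primes dividing $N$. Each of these has finitely many extensions to $K$, all discrete. Let $V$ consist of these extensions, normalized to have value group $\Z$.

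Suppose that $a\in A$ and $v(a)\ge-k$ for all $v\in V$. The coefficients of the minimal polynomial of $a$ over $F$ lie in the integrally closed ring $A_0[t_1,\dots,t_n]$. Up to sign they are elementary symmetric functions of at most $m$ conjugates of $a$, so each of the chosen valuations of $F$ is at least $-mk$ on them. They therefore belong to the set $L$ of polynomials of degree at most $mk$ with coefficients in $F_0$ in positive characteristic, and in $N^{-mk}\Z$ in characteristic zero. In the first case $L$ is finite and we take $\Sigma=\emptyset$.

In the second case $L$ is a lattice in the real vector space of polynomials of degree at most $mk$. The points of $\C^n$ with algebraically independent coordinates are dense. So we can choose finitely many of them, say $\omega_j$, such that $f\mapsto\max_j|f(\omega_j)|$ is a norm on this space. Each $\omega_j$ defines an embedding $F\to\C$, and we let $\Sigma$ be the set of all their extensions to $K$. If $|\iota(a)|\le R$ for all $\iota\in\Sigma$, then the coefficients of the minimal polynomial of $a$ have norm at most $(2R)^m$. The number of such elements of $L$ is bounded by a polynomial in $R$, and each minimal polynomial has at most $m$ roots.
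\end{proof}

\begin{thm}\label{thm-linear}
Let $K$ be any field and let $\Gamma$ be any subgroup of $GL_3(K)$, with the discrete topology. Then $\Gamma$ is $L^4$-approximable. In particular, $L^p(VN(\Gamma))$ has the CCAP for $4/3\le p\le4$.
\end{thm}

\begin{proof}
By section \ref{subsec-mult} we may assume that $\Gamma$ is finitely generated. Then $\Gamma\subseteq GL_3(A)$ for a finitely generated domain $A$, and we may replace $K$ by its fraction field. Let $V$ be given by Lemma \ref{lem-ring} and put $\ell_0=\sum_{v\in V}\ell_v$. This is an integer valued tripod function on $\Gamma$, and $e^{-t\ell_0}\to1$ pointwise as $t\to0$. By Proposition \ref{prop-truncation}(2) it is enough to prove that $\psi\in\B$ whenever $\|\psi\|_\M\le1$ and $\ell_0$ is bounded by some integer $k$ on the support of $\psi$.

Choose $\Sigma$ for this $k$ and put $\ell_1(g)=\sum_{\iota\in\Sigma}\ell_\C(\iota(g))$, again a tripod function. By \eqref{eq-valuation}, Proposition \ref{prop-complex-field} and Lemma \ref{lem-ring}, applied to the nine matrix entries, the number of $g$ in the support of $\psi$ with $\ell_1(g)\le n$ grows at most exponentially in $n$. Hence $\psi e^{-s\ell_1}\in\ell^1(\Gamma)\subseteq\M_0$ for large $s$. By Proposition \ref{prop-truncation}(1) and Theorem \ref{thm-contraction}, the function $\psi e^{-t\ell_1}$ lies in the unit ball of $\M_0$ for every $t>0$. Letting $t\to0$ gives $\psi\in\B$.
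\end{proof}

Approximation at a single exponent can distinguish von Neumann algebras, as was pointed out in \cite{dLdlS} and used for $SL_3(\Z)$ in \cite{LL}. Our two theorems give the following.

\begin{cor}
Let $\Gamma$ be a group acting metrically properly on a CAT(0) triangle complex, or a subgroup of $GL_3(K)$ for some field $K$. Let $r\ge5$, and let $\Lambda$ be $SL_r(\Z)$ or a lattice in $SL_r(F)$ for a non-archimedean local field $F$. Then $VN(\Lambda)$ has no embedding preserving the normalized traces into $q(M_n\otimes VN(\Gamma))q$, for any $n$ and any non-zero projection $q$.
\end{cor}

\begin{proof}
The space $L^4(M_n\otimes VN(\Gamma))$ has the CCAP. Given such an embedding, compression by $q$ followed by the trace preserving conditional expectation is a completely contractive projection onto a copy of $L^4(VN(\Lambda))$. That space would then have the CCAP. However, $L^p(VN(\Lambda))$ fails the CBAP for $3<p<\infty$, by \cite[Theorem 1.1]{dLdlS} for $SL_r(\Z)$ and by \cite[Theorem A]{LdlS} in the non-archimedean case.
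\end{proof}

\begin{rem}
(1) The interval in Theorem \ref{thm-linear} is optimal, as $SL_3(\Z)$ shows \cite{LdlS}.

(2) The proof of Theorem \ref{thm-identity} uses that a vertex has at most two parents. We do not know whether Theorem \ref{thm-complex}(2) holds for systolic complexes of higher dimension.

(3) Our method gives no approximation result for $SL_r(\Z)$ with $r\ge4$. For large $r$ this appears to be a problem of a different nature: de la Salle \cite{dlS} has shown that the OAP of $L^p(VN(SL_{2n-1}(\Z)))$ for some $p\ne2$ would imply a form of the Kakeya conjecture in dimension $n$.
\end{rem}

\end{document}
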